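\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\vol}{vol}

\title{Explicit decay rates of $p$-adic exponential sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study exponential sums modulo $p^m$ for polynomials, and polynomial maps, of degree $d$ in $n$ variables whose leading forms are singular in dimension at most $s$. The conjectured decay rate, uniformly in $p$, is $(n-s)/d$, and the best known rate is $(n-s)/(2d-2)$. We obtain the rate $2(n-s)/(3d-1)$ for all $d\geq4$. We also obtain the conjectured rate up to a factor $1-o(1)$ as $d\to\infty$, provided that $d\leq n-s\leq d^{1+o(1)}$. The proofs rest on a B\'ezout inequality for $p$-adic sublevel sets, and they cover all primes, including those of bad reduction.
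\end{abstract}

\maketitle

\section{Introduction}

Let $f=(f_1,\ldots,f_r)$ be a tuple of polynomials over $\Z$ of degree at most $d$ in $n$ variables, with $d\geq3$. For a prime $p$ and $y\in\Q_p^r$ put
\[
E_p(y)=\int_{\Z_p^n}\psi(\langle y,f(x)\rangle)\,|dx|,
\]
where $\psi$ is the standard additive character of $\Q_p$. When $|y|=p^m>1$, this is a normalized exponential sum modulo $p^m$. In the last chapter of his thesis \cite{C1}, Cluckers shows by cell decomposition that, for dominant $f$, there are $\alpha<0$ and $c>0$ with $|E_p(y)|<c|y|^\alpha$. He leaves open how $\alpha$ depends on $f$ and whether the bound is uniform in $p$.

For $c\in\C^r$, consider the critical locus in $\C^n$ of the homogeneous part of degree $d$ of $\langle c,f\rangle$. Let $s$ be its largest dimension over all $c\neq0$. We assume throughout that $s<n$. Call a real number $\theta$ \emph{admissible} for $f$ if for each $\varepsilon>0$ there is a constant $C$ such that
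\begin{equation}\label{eq:adm}
|E_p(y)|\leq C|y|^{-\theta+\varepsilon}\qquad\text{for all primes $p$ and all $y$ with $|y|>1$.}
\end{equation}
By the Chinese remainder theorem, the normalized sums modulo an arbitrary integer $N$ are then $O(N^{-\theta+\varepsilon})$ for each $\varepsilon>0$.

For $r=1$, Cluckers and Nguyen \cite{CN} conjecture, following Igusa \cite{Ig}, that $(n-s)/d$ is admissible. Diagonal forms show that this would be optimal. The conjecture is known when $n-s\leq d$ and when $n\leq4$ \cite{CMN,CN}. Birch \cite{Bi} obtained the exponent $(n-s)/(2^{d-1}(d-1))$ for forms, and Nguyen \cite{N1} proved that
\[
\frac{n-s}{2(d-1)}
\]
is admissible. To our knowledge this is the best general exponent so far, even for a fixed prime and $s=0$; see the recent survey \cite[\S1.1]{C2}.

Our first result improves it in every degree $d\geq 4$, and in degree $3$ for each fixed prime. Put
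\[
\gamma=1\ \text{ if }d\geq4,\qquad
\gamma=\frac{1+\log(2\log2)}{2\log2}=0.9569\ldots\ \text{ if }d=3.
\]

\begin{theorem}\label{thm:A}
There is a constant $C$, depending only on $n$, $d$ and the degree $d$ parts of the $f_i$, such that for all $p$ and all $y$ with $|y|=p^m>1$,
\[
|E_p(y)|\leq C\,(1+m\log p)^{2n}\;p^{-\gamma\frac{n-s}{d-1}\lfloor 2m/3\rfloor}.
\]
Moreover, if $d\geq4$ then $2(n-s)/(3d-1)$ is admissible.
\end{theorem}

For a fixed prime the decay rate is thus at least $2(n-s)/(3d-3)$ when $d\geq4$, and at least $0.318(n-s)$ for cubics.

Our second result reaches the conjectured exponent asymptotically.

\begin{theorem}\label{thm:B}
There is an absolute constant $C_0$ such that, if $\sigma=(n-s)/d\geq1$, then
\[
\sigma\Bigl(1-C_0\frac{\log 2\sigma}{\log d}\Bigr)
\]
is admissible.
\end{theorem}

\begin{cor}\label{cor:C}
Let $r=1$ and $d\geq4$. The singular series of $f$ converges absolutely if
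\[
n-s\geq\min\{3d,\ 2d+C_1d/\log d\},
\]
where $C_1$ is an absolute constant.
\end{cor}

The condition obtained in \cite{N1} is $n-s>4(d-1)$, and the conjecture would give $n-s>2d$. We do not prove the conjecture itself; the last section says where our arguments stop.

Both theorems use Proposition~\ref{prop:bezout}, which constrains the shape of the set where the gradient is small. It is a $p$-adic, measure-theoretic version of the inequality of de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM} between multiplicities and log canonical thresholds. As in their work, the proof compares lengths by passing to leading monomials.

For Theorem~\ref{thm:A} we cut $\Z_p^n$ into balls on which the phase is quadratic. This step is not new. In particular, Nguyen \cite[Theorem C]{N2} uses the Hessian in this way to bound the decay rate, for large $p$, in terms of generalized log canonical thresholds. What we add is an estimate of the resulting sum in terms of $n$, $s$ and $d$ alone.

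For Theorem~\ref{thm:B} we average the phase along a random subspace of small dimension. This idea comes from work on bias and rank of polynomials over finite fields \cite{BV,GT,KL,BL}; see \cite{KZ} for a $p$-adic result of that kind. Here it shows that, on the balls which contribute to the integral, the gradient is a combination of a few gradients of polynomials of lower degree.

\section{Notation and terminology}

We write $v$ for the $p$-adic valuation, $|\cdot|$ for the $p$-adic or complex norm, and $\vol$ for the Haar measure with $\vol(\Z_p^n)=1$. The character $\psi$ has kernel $\Z_p$. A \emph{$\rho$-ball} is a coset of $p^\rho\Z_p^n$ in $\Z_p^n$. The Gauss norm $\|P\|$ of a polynomial $P$ over $\Q_p$ is the largest norm of a coefficient. Throughout,
\[
e=d-1.
\]
For a polynomial $g$ we let $g_d$ be its homogeneous part of degree $d$.

\begin{definition}
Let $R\geq1$ be an integer. A polynomial $g\in\Z_p[x_1,\ldots,x_n]$ of degree $d$ is \emph{$R$-regular} if there are $e^n$ forms $\omega_i\in\Z_p[x]$ such that
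\[
R\,\Z_p[x]\subset\sum_i\Z_p\,\omega_i+(\partial_1g_d,\ldots,\partial_ng_d).
\]
\end{definition}

\begin{lemma}\label{lem:slice}
There is an integer $R$, divisible by $d$ and depending only on the degree $d$ parts of the $f_i$, with the following property. For each $p$ and each $c\in\Z_p^r$ with $|c|=1$, there is $U\in\mathrm{SL}_n(\Z)$ such that for all $z\in\Z_p^s$ the polynomial
\[
x\mapsto\langle c,f\rangle(U(x,z))
\]
in $n-s$ variables is $R$-regular.
\end{lemma}

\begin{proof}
Put $\nu=n-s$. Let $\phi_{U,c}$ be the degree $d$ part of the displayed polynomial; it does not depend on $z$. For $j\leq j_0=\nu(e-1)+1$, consider the map
\[
(A_1,\ldots,A_\nu)\mapsto\sum_lA_l\,\partial_l\phi_{U,c}
\]
from tuples of forms of degree $j-e$ to forms of degree $j$. Its matrix has entries in $\Z[c]$.

For a regular sequence of $\nu$ forms of degree $e$, the analogous map has a rank $r_j$ which does not depend on the sequence. The cokernels have total dimension $e^\nu$, and the one in degree $j_0$ is zero. Regular sequences are dense among all sequences, so the rank never exceeds $r_j$. Let $J_U\subset\Z[c]$ be the product over $j\leq j_0$ of the ideals of $r_j$-minors.

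Let $c\in\C^r$ be nonzero. By Bertini's theorem and the Zariski density of $\mathrm{SL}_n(\Z)$ in $\mathrm{SL}_n(\C)$, there is $U$ for which $\phi_{U,c}$ has no nonzero critical point. Then $J_U$ does not vanish at $c$. By the Nullstellensatz, $\sum_UJ_U$ contains $Rc_1^A,\ldots,Rc_r^A$ for some positive integers $R$ and $A$, and we may take $R$ divisible by $d$.

Now let $c\in\Z_p^r$ with $|c|=1$. There is $U$ such that, for each $j\leq j_0$, some $r_j$-minor has valuation at most $v(R)$ at $c$. So in each degree $j\leq j_0$ the cokernel over $\Z_p$ has the expected rank, and its torsion is killed by $R$. The cokernel in degree $j_0$, and hence in all higher degrees, is killed by $R$. Take for the $\omega_i$ lifts of bases of the free quotients.
\end{proof}

By Fubini's theorem and Lemma~\ref{lem:slice}, it suffices to bound
\[
I(g,m)=\int_{\Z_p^n}\psi(g(x)/p^m)\,|dx|
\]
uniformly over $R$-regular polynomials $g$. Until the proofs of the main theorems, $g$ is such a polynomial, $d$ divides $R$, and $n$ denotes the number of variables of $g$. Constants implied by $\ll$ depend only on $n$, $d$ and $R$, and in Section~\ref{sec:large} also on the parameters $K$ and $\eta$ introduced there.

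\begin{lemma}\label{lem:small}
We have $|I(g,1)|\ll p^{-n/2}$, and $|I(g,m)|\ll p^{-n}$ for $m\geq2$.
\end{lemma}

\begin{proof}
We may suppose that $p\nmid R$. Then $\F_p[x]/(\nabla g_d)$ is finite dimensional, so $g_d$ is nonsingular modulo $p$, and $p\nmid d$. Deligne's theorem \cite[Th\'eor\`eme 8.4]{De} gives $|I(g,1)|\leq e^np^{-n/2}$.

By induction on the degree, the $\omega_i$ also span $\F_p[x]/(\nabla g)$. So $\nabla g\equiv0\bmod p$ has at most $e^n$ solutions modulo $p$. For $m\geq2$, the integral over an $(m-1)$-ball vanishes unless $\nabla g\equiv0\bmod p$ on that ball.
\end{proof}

\section{A B\'ezout inequality for sublevel sets}

We measure a set one coordinate at a time. All sets in this section are open and closed.

\begin{definition}
Let $w=(w_1,\ldots,w_N)$ be a tuple of nonnegative reals. A set $X\subset\Z_p^N$ is \emph{$w$-thick} if the set of $x'\in\Z_p^{N-1}$ whose fiber $X_{x'}\subset\Z_p$ has measure at least $p^{-w_N}$ is $(w_1,\ldots,w_{N-1})$-thick. For $N=0$, thick means nonempty.
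\end{definition}

\begin{lemma}\label{lem:thick}
A nonempty union $X\subset\Z_p^N$ of $M$-balls is $w$-thick for some $w$ with
\[
\vol(X)\leq(2+2M\log_2p)^N\,p^{-(w_1+\cdots+w_N)}.
\]
\end{lemma}

\begin{proof}
The nonempty fibers have measure between $p^{-M}$ and $1$. Sort them into at most $1+M\log_2p$ ranges of the form $[\mu,2\mu)$, and choose the range that carries the largest part of $X$. Put $p^{-w_N}=\mu$ and apply induction to the set of $x'$ whose fiber lies in that range.
\end{proof}

Order monomials lexicographically, with $x_N>\cdots>x_1$.

\begin{lemma}\label{lem:remez}
If $X$ is $w$-thick and $P\in\Q_p[x_1,\ldots,x_N]$ has leading term $cx^\alpha$, then
\[
\sup_X|P|\geq|c|\prod_i(p^{-w_i}/3)^{\alpha_i}.
\]
\end{lemma}

\begin{proof}
Let $N=1$ and $\mu=\vol(X)$. For $a$ algebraic over $\Q_p$, the set $\{x\in\Z_p\mid|x-a|\leq t\}$ has measure at most $t$. Hence
\[
-\int_X\log|x-a|\,|dx|\leq\int_0^\infty\min\{\mu,\exp(-u)\}\,du=\mu(1-\log\mu).
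\]
Summing over the roots of $P$ shows that the mean of $\log|P|$ on $X$ is at least $\log|c|+\alpha_1(\log\mu-1)$, which suffices. For general $N$, apply this on the fibers, and apply induction to the coefficient of $x_N^{\alpha_N}$.
\end{proof}

Let $\lambda=(\lambda_1,\ldots,\lambda_b)$ be further variables, with $b\geq0$. Let $h_1,\ldots,h_n\in\Z_p[x,\lambda]$ be such that each $h_l-\partial_lg_d$ has degree less than $e$ in $x$ and at most $1$ in $\lambda$. For an integer $M\geq1$ put
\[
N=n+b,\qquad X=\{(x,\lambda)\in\Z_p^N\mid h(x,\lambda)\equiv0\bmod p^M\}.
\]
Put also $\delta=v(R)+\log_p3$, and note that $p^\delta\leq3R$.

\begin{prop}\label{prop:bezout}
Suppose that $X$ is $w$-thick. Let $W_i\geq w_i+\delta$ for $i=1,\ldots,N$, and let $W_0=\min_iW_i$. Then
\[
\prod_{i=1}^N\frac M{W_i}\leq e^n\binom{N+1}b\Bigl(\frac M{W_0}\Bigr)^b.
\]
In particular, if $b=0$ then $\sum_i\log(eW_i/M)\geq0$.
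\end{prop}

\begin{proof}
For a $\Z_p$-module $\Lambda\subset\Z_p[x,\lambda]$, let $\ell_\tau(\Lambda)$ be the length of its image in the module of functions $X\to\Z_p/p^\tau\Z_p$. Let $q$ be an integer tending to infinity, and put $\tau=qM$ and $D=\lceil\tau/W_0\rceil$. Write $z=(x,\lambda)$, and let $\Lambda$ be spanned by the monomials $(Rz)^\alpha$ with $|\alpha|\leq D$.

Suppose that $P\in\Lambda$ vanishes on $X$ modulo $p^\tau$ and has leading term $c(Rz)^\alpha$. By Lemma~\ref{lem:remez}, $v(c)\geq\tau-\alpha\cdot W$. Every $\alpha$ with $\alpha\cdot W<\tau$ satisfies $|\alpha|\leq D$. Filtering $\Lambda$ by leading monomials therefore gives
\begin{equation}\label{eq:lower}
\ell_\tau(\Lambda)\geq\sum_\alpha\max\{\tau-\alpha\cdot W,0\}=(1+o(1))\frac{(qM)^{N+1}}{(N+1)!\prod_iW_i}.
\end{equation}

For an upper bound, let $\Lambda_j$ be the $\Z_p$-span of the polynomials $\omega_ih^\beta\lambda^{\beta'}$ with $\beta$ arbitrary and $|\beta'|\leq j$. We claim that $R^{j+1}x^\alpha\in\Lambda_j$ whenever $|\alpha|=j$. By $R$-regularity,
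\[
Rx^\alpha=\sum_ic_i\omega_i+\sum_lA_lh_l-\sum_lA_l(h_l-\partial_lg_d),
\]
where the $A_l\in\Z_p[x]$ are forms of degree $j-e$, and are zero if $j<e$. The last sum has degree less than $j$ in $x$ and at most $1$ in $\lambda$. So the claim follows by induction on $j$, and hence $R\Lambda\subset\Lambda_D$.

On $X$, the generator $\omega_ih^\beta\lambda^{\beta'}$ is divisible by $p^{M|\beta|}$. Thus
\begin{align*}
\ell_\tau(\Lambda)=\ell_{\tau+v(R)}(R\Lambda)
&\leq e^n\binom{D+b}b\sum_\beta\max\{\tau+v(R)-M|\beta|,0\}\\
&=(1+o(1))\,e^n\,\frac{(qM/W_0)^b}{b!}\,\frac{Mq^{n+1}}{(n+1)!}.
\end{align*}
Comparison with \eqref{eq:lower} proves the proposition.
\end{proof}

\begin{cor}\label{cor:mult}
Let $S\subset\Z_p^n$ be the projection of $X$ to the $x$-coordinates. Then
\[
\vol(S)\ll(1+M\log p)^n\,p^{-\theta_2M},\qquad
\theta_2=\frac1e\Bigl(n-\frac ne-b\log\bigl(2e^2(n+b+1)\bigr)\Bigr).
\]
\end{cor}

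\begin{proof}
If $M<\delta$ then $p^M\leq3R$ and the bound is trivial. So suppose that $M\geq\delta$ and that $S$ is nonempty. Choose $(w_1,\ldots,w_n)$ for $S$ by Lemma~\ref{lem:thick}. Since $X$ is a union of $M$-balls, it is $(w_1,\ldots,w_n,M,\ldots,M)$-thick.

Apply Proposition~\ref{prop:bezout} with $W_i=w_i+\delta+M/e^2$ for $i\leq n$ and $W_i=2M$ for $i>n$. Since $W_0\geq M/e^2$, we get
\[
\sum_{i\leq n}\log(eW_i/M)\geq-b\log\bigl(2e^2(n+b+1)\bigr).
\]
The inequality $t\geq1+\log t$ now gives $\sum_{i\leq n}w_i+n\delta\geq\theta_2M$.
\end{proof}

\section{Quadratic phases}

Let $H$ be the Hessian matrix of $g$, and put
\[
X_M=\{x\in\Z_p^n\mid\nabla g(x)\equiv0\bmod p^M\}.
\]
For $0\leq u\leq\rho$, the matrix $H$ is constant modulo $p^u$ on each $\rho$-ball $B$. We define $D_u(B)$ by
\[
\vol\{z\in\Z_p^n\mid Hz\equiv0\bmod p^u\}=p^{-D_u(B)}.
\]
We first recall the evaluation of Gauss sums, in the form that we need.

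\begin{lemma}\label{lem:gauss}
Let $m\geq2$, $\rho=\lceil m/3\rceil$, $M=m-\rho$ and $u=M-\rho$. The mean of $\psi(g/p^m)$ over a $\rho$-ball $B$ has norm $0$ or $p^{-D_u(B)/2}$. Suppose that it is nonzero. If $p$ is odd, then $B$ meets $X_M$. If $p=2$, then the $(\rho-1)$-ball containing $B$ meets $X_{M-2}$.
\end{lemma}

\begin{proof}
Note that $0\leq u\leq\rho$. Fix $x_0\in B$ and write $H=H(x_0)$. Modulo $\Z_p$ and up to a constant, $g(x_0+p^\rho z)/p^m$ equals
\[
G(z)=p^{-M}\nabla g(x_0)\cdot z+p^{-u}Q(z),
\]
where $Q$ is a quadratic form over $\Z_p$ with $2Q(z)=z^THz$. Let $Z=\{z\in\Z_p^n\mid Hz\equiv0\bmod p^u\}$. The squared norm of the mean is
\[
\iint\psi(G(z+z')-G(z'))\,|dz'|\,|dz|=\int_Z\psi(G(z))\,|dz|.
\]
Since $\psi\circ G$ is a character of $Z$, this is $\vol(Z)$ if $G(Z)\subset\Z_p$ and is zero otherwise.

Suppose that $G(Z)\subset\Z_p$. As $2Q(Z)\subset p^u\Z_p$, the vector $2p^{-M}\nabla g(x_0)$ lies in the dual lattice of $Z$, which is $\Z_p^n+p^{-u}H\Z_p^n$. So $2\nabla g(x_0)+p^\rho Hz\equiv0\bmod p^M$ for some $z\in\Z_p^n$. By Taylor's formula and $M\leq2\rho$, the point $x_0+p^\rho z/2$ is as required.
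\end{proof}

The next proposition is the main step towards Theorem~\ref{thm:A}.

\begin{prop}\label{prop:count}
Let $1\leq\rho\leq M\leq2\rho$ and $u=M-\rho$. Then
\[
\sum_Bp^{-n\rho-D_u(B)/2}\ll(1+M\log p)^{2n}\,p^{-\gamma nM/e},
\]
where $B$ runs over the $\rho$-balls that meet $X_M$.
\end{prop}

\begin{proof}
For each $B$, perform Gaussian elimination on the Hessian at a point of $B$, always choosing a pivot of least valuation. Let $a_1\leq\cdots\leq a_n\leq\infty$ be the valuations of the pivots, and let $k$ be the number of $j$ with $a_j<u$. Then
\[
D_u(B)=\sum_{j\leq k}(u-a_j).
\]
The \emph{type} of $B$ consists of $k$, of $a_1,\ldots,a_k$, and of the order in which rows and columns were used. There are $\ll(1+M)^n$ types, so we fix one that occurs.

Renumber the variables so that the $j$-th pivot lies in column $n+1-j$. Write $x=(x',x'')$, where $x''$ consists of the last $k$ coordinates, and write $B=B'\times B''$ accordingly. Let $S\subset\Z_p^{n-k}$ be the union of the $B'$ over the balls of our type.

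\emph{Step 1: the fibers of $X_M$ over $S$.} The column operations give vectors $v_1,\ldots,v_n\in\Z_p^n$ with $Hv_j\equiv0\bmod p^{\min\{a_j,u\}}$ on $B$. Coordinate $n+1-j$ of $v_j$ is $1$, and its earlier coordinates are zero. Since $M\leq2\rho$, the set $X_M\cap B$ is stable under translation by $\Z_p$-multiples of
\[
p^{M-a_j}v_j\quad(j\leq k)\qquad\text{and}\qquad p^\rho v_j\quad(j>k).
\]
The second family shows that $X_M\cap B$ projects onto $B'$. The first then shows that each fiber of $X_M$ over $S$ is $(M-a_k,\ldots,M-a_1)$-thick.

\emph{Step 2: each $x'\in S$ lies in $B'$ for at most $e^k$ balls $B$ of our type.} Let $J$ be the set of the first $k$ pivot rows. Suppose that $x'\in B'$, and choose $(x',x'')\in X_M\cap B$ by Step~1. Let $H_0$ be the submatrix of $H(x',x'')$ on the rows $J$ and the last $k$ columns. Since $a_k<u\leq\rho$, the entries of $H_0^{-1}$ lie in $p^{-a_k}\Z_p$. Hence the polynomial map
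\[
z\mapsto p^{-\rho}H_0^{-1}\bigl(\partial_ig(x',x''+p^\rho z)\bigr)_{i\in J}
\]
has coefficients in $\Z_p$ and is congruent to the identity modulo $p$. By Hensel's lemma, the system $\partial_ig(x',\cdot)=0$, $i\in J$, has a simple zero in $B''$. By B\'ezout's theorem it has at most $e^k$ simple zeros in all.

\emph{Step 3: the estimate.} Choose $w_1,\ldots,w_{n-k}$ for $S$ by Lemma~\ref{lem:thick}, and put $w_{n+1-j}=M-a_j$ for $j\leq k$. By Step~2, the contribution of our type is at most
\[
e^k\vol(S)\,p^{-k\rho-\frac12\sum_{j\leq k}(u-a_j)}\ll(1+M\log p)^np^{-T},
\]
where
\[
T=\sum_{i\leq n-k}w_i+\sum_{i>n-k}\frac{\rho+w_i}2.
\]
Put $t_i=e(w_i+\delta)/M$. By Step~1 the set $X_M$ is $w$-thick, so Proposition~\ref{prop:bezout} with $b=0$ gives $\sum_i\log t_i\geq0$. Since $\rho\geq M/2$,
\[
T+n\delta\geq\frac Me\sum_{i=1}^n\min\Bigl\{t_i,\ \frac e4+\frac{t_i}2\Bigr\}.
\]
For $\kappa>0$, the minima over $t>0$ of $t-\kappa\log t$ and of $e/4+t/2-\kappa\log t$ are
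\[
\kappa(1-\log\kappa)\qquad\text{and}\qquad\kappa(1-\log\kappa)+e/4-\kappa\log2.
\]
Take $\kappa=1$ if $e\geq3$, and $\kappa=1/(2\log2)$ if $e=2$. In both cases $\kappa(1-\log\kappa)=\gamma$ and $e/4\geq\kappa\log2$. Therefore
\[
T+n\delta\geq\frac Me\sum_i(\gamma+\kappa\log t_i)\geq\frac{\gamma nM}e.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We claim that, with $M=\lfloor2m/3\rfloor$,
\begin{equation}\label{eq:A}
|I(g,m)|\ll(1+m\log p)^{2n}p^{-\gamma nM/e}.
\end{equation}
This is trivial for $m=1$. For $m\geq2$ and odd $p$, it follows from Lemma~\ref{lem:gauss} and Proposition~\ref{prop:count}. For $p=2$ we may suppose that $m\geq7$. We then apply Proposition~\ref{prop:count} with $\rho-1$ and $M-2$ in place of $\rho$ and $M$, noting that $D_{u-1}\leq D_u$.

Let $d\geq4$ and $m\geq2$. Since $2m\leq3M+2$, we have
\[
\max\Bigl\{1,\frac Me\Bigr\}\geq\frac{3M+2}{3e+2}\geq\frac{2m}{3d-1}.
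\]
So \eqref{eq:A} and Lemma~\ref{lem:small} give
\[
|I(g,m)|\ll(1+m\log p)^{2n}p^{-2nm/(3d-1)}.
\]
This also holds for $m=1$, by Lemma~\ref{lem:small}. Both parts of the theorem now follow from Lemma~\ref{lem:slice}.
\end{proof}

\section{Decay rates in large degree}\label{sec:large}

We now work on larger balls, where the phase is no longer quadratic. The following lemma takes the place of Lemma~\ref{lem:gauss}.

Fix an integer $a=a(p,n,d)\geq0$ such that every nonzero $P\in\Q_p[z_1,\ldots,z_n]$ of degree at most $nd$ satisfies
\begin{equation}\label{eq:sublevel}
\vol\{z\in\Z_p^n\mid|P(z)|\geq p^{-a}\|P\|\}\geq1/2.
\end{equation}
Such an $a$ exists, because zero sets have measure zero and the polynomials of norm $1$ form a compact set. For $p\geq2nd$ we take $a=0$, as the Schwartz--Zippel lemma allows.

\begin{lemma}\label{lem:flow}
Let $G,Q_1,\ldots,Q_b\in\Q_p[z_1,\ldots,z_n]$ have degree at most $d$. At least one of the following holds.
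\begin{enumerate}
\item[(i)] There is an open and closed set $\Omega\subset\Z_p^n$ of measure at least $1/2$ such that, for every function $\Phi:(\Q_p/\Z_p)^b\to\C$,
\[
\int_\Omega\psi(G)\,\Phi(Q_1,\ldots,Q_b)\,|dz|=0.
\]
\item[(ii)] For all $z$ in a subset of $\Z_p^n$ of measure at least $1/2$,
\[
p^{3a+2}\,\nabla G(z)\in\Z_p^n+\sum_i\Z_p\nabla Q_i(z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
From the standard basis vectors and the $\nabla Q_i$, choose $n$ columns of a matrix $T$ so that $\|\det T\|$ is maximal. Choose $c\in\Q_p^\times$ with $|c|=\|\det T\|$. Let $\xi_1,\ldots,\xi_n$ be the rows of $c^{-1}\operatorname{adj}T$, viewed as polynomial vector fields. By Cramer's rule and maximality, the coefficients of the $\xi_j$ and the polynomials $\xi_jQ_i$ all lie in $\Z_p[z]$. Put $\Theta_j=\xi_jG$. Then $\det T$ and the $\Theta_j$ have degree at most $nd$, and
\[
\nabla G=T\cdot\bigl(c\,\Theta_j/\det T\bigr)_j.
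\]
If $\|\Theta_j\|\leq p^{2a+2}$ for all $j$, then (ii) follows from \eqref{eq:sublevel} applied to $\det T$.

Otherwise there is $\xi=\xi_j$ such that $\Theta=\xi G$ has $\|\Theta\|>p^{2a+2}$. Let
\[
\Omega=\{z\in\Z_p^n\mid|\Theta(z)|\geq p^{-a}\|\Theta\|\},\qquad\ell=a+2.
\]
For $t\in\Z_p$, let $\phi_t=\exp(p^\ell t\,\xi)$ be the flow of $\xi$. For any polynomial $P$ we have
\[
P\circ\phi_t=P+\sum_{i\geq1}\frac{p^{\ell i}}{i!}\,t^i\,\xi^iP,\qquad\|\xi^iP\|\leq\|\xi P\|\leq\|P\|.
\]
The series converges, since $v(p^{\ell i}/i!)\geq\ell i-(i-1)$. This valuation is at least $2\ell-1$ for $i\geq2$.

The map $\phi_t$ is given by restricted power series congruent to the identity modulo $p^\ell$. It is therefore an isometric bijection of $\Z_p^n$ and preserves the measure. The displayed formula shows that it preserves $\Omega$, and that it preserves each $Q_i$ modulo $\Z_p$. For $z\in\Omega$ it also gives
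\[
G(\phi_t(z))-G(z)=p^\ell\Theta(z)\Bigl(t+\sum_{i\geq2}c_it^i\Bigr),
\]
with $c_i\to0$ and $|c_i|\leq p^{-(2\ell-1)+\ell+a}=p^{-1}$. The expression in parentheses is an isometric bijection of $\Z_p$ as a function of $t$, and $|p^\ell\Theta(z)|>1$. Hence
\[
\int_{\Z_p}\psi(G(\phi_t(z)))\,|dt|=0.
\]
Substituting $\phi_t(z)$ for $z$ in the integral of (i) and averaging over $t$ proves (i).
\end{proof}

We prove the following more precise form of Theorem~\ref{thm:B}.

\begin{prop}\label{prop:general}
Let $K$ be an integer with $3\leq K\leq d$, and let $\eta>0$. Put
\[
k=\Bigl\lceil\frac{2n}{d\eta}\Bigr\rceil,\qquad b=\binom{k+K-2}k-1,\qquad\theta_1=1-\frac1K-\eta-\frac4d,
\]
and let $\theta_2$ be as in Corollary~\ref{cor:mult}. If $\theta_1$ and $\theta_2$ are positive, then for all $m\geq1$,
\[
|I(g,m)|\ll(1+m\log p)^n\,p^{-\theta_1\theta_2m}.
\]
\end{prop}

\begin{proof}
We have $\theta_1\theta_2\leq n(e-1)/e^2\leq n/d$. By Lemma~\ref{lem:small} we may therefore suppose that $m>d$. Put
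\[
\rho=\lceil m/K\rceil,\qquad\rho'=\rho+\lceil\eta m\rceil,\qquad M=m-\rho'-(3a+2).
\]
Then $M\geq\theta_1m-3a$, and $p^a\ll1$. We may suppose that $\rho\geq3a+2$ and $M\geq1$. Indeed, this is automatic when $a=0$, and for the finitely many other primes it excludes only boundedly many $m$.

\emph{Step 1: averaging along a subspace.} Let $F=\psi(g/p^m)$. For an $n\times k$ matrix $V$ over $\Z_p$, put
\[
\Gamma(x)=\int_{\Z_p^k}F(x+p^\rho Vu)\,|du|.
\]
Then $|\Gamma|\leq1$ and $\int\Gamma=I(g,m)$. Let $\bar\Gamma(x)$ be the mean of $\Gamma$ over the $\rho'$-ball containing $x$.

Expand $F$ in the characters $\psi(\zeta\cdot x)$, with $\zeta\in(\Q_p/\Z_p)^n$. The function $\Gamma-\bar\Gamma$ consists of those terms for which $p^\rho V^T\zeta=0$ and $p^{\rho'}\zeta\neq0$. If $p^{\rho'}\zeta\neq0$ and $V$ is chosen at random, then $p^\rho V^T\zeta=0$ with probability at most $p^{-k(\rho'-\rho)}$. By Parseval's identity we can thus fix $V$ so that
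\begin{equation}\label{eq:var}
\int_{\Z_p^n}|\Gamma-\bar\Gamma|^2\,|dx|\leq p^{-k(\rho'-\rho)}\leq p^{-2nm/d}.
\end{equation}

Call a $\rho'$-ball $B$ \emph{good} if the mean of $|\Gamma-\bar\Gamma|^2$ over $B$ is less than $\frac12|\bar\Gamma(B)|^2$. By \eqref{eq:var} and the Cauchy--Schwarz inequality, the other balls contribute at most $\sqrt2\,p^{-nm/d}$ to $|I(g,m)|$. The same inequality shows that, for a good ball $B$,
\begin{equation}\label{eq:nonzero}
\int_\Omega\Gamma\,|dx|\neq0\qquad\text{whenever }\Omega\subset B\text{ and }\vol(\Omega)\geq\tfrac12\vol(B).
\end{equation}

\emph{Step 2: the gradient on a good ball.} Write
\[
g(x+p^\rho Vu)=g(x)+\sum_{\alpha\neq0}p^{\rho|\alpha|}P_\alpha(x)u^\alpha.
\]
The $P_\alpha\in\Z_p[x]$ have degree at most $d-1$, and they do not depend on any ball. Let $B$ be good. Parametrize it by $x=x_0+p^{\rho'}z$, and put
\[
G(z)=p^{-m}g(x),\qquad Q_\alpha(z)=p^{\rho|\alpha|-m}P_\alpha(x).
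\]
For $|\alpha|\geq K-1$ the function $Q_\alpha$ is constant modulo $\Z_p$, because $(K-1)\rho+\rho'\geq m$. Hence, on $B$, the function $\Gamma$ is $\psi(G)$ times a function of the classes modulo $\Z_p$ of the $b$ polynomials $Q_\alpha$ with $1\leq|\alpha|\leq K-2$.

By \eqref{eq:nonzero}, alternative (i) of Lemma~\ref{lem:flow} fails. So (ii) holds, which means that on at least half of $B$,
\[
\nabla g(x)\in p^M\Z_p^n+\sum_{1\leq|\alpha|\leq K-2}p^{\rho|\alpha|-3a-2}\,\Z_p\nabla P_\alpha(x).
\]
Since $\rho\geq3a+2$, at least half of $B$ lies in
\[
S=\Bigl\{x\in\Z_p^n\Bigm|\exists\lambda\in\Z_p^b:\ \nabla g(x)-\sum_\alpha\lambda_\alpha\nabla P_\alpha(x)\equiv0\bmod p^M\Bigr\}.
\]

\emph{Step 3: conclusion.} The good balls contribute at most $2\vol(S)$ to $|I(g,m)|$. The entries of $\nabla P_\alpha$ have degree less than $e$, so Corollary~\ref{cor:mult} applies to $S$. It gives
\[
\vol(S)\ll(1+m\log p)^np^{-\theta_2M}\ll(1+m\log p)^np^{-\theta_1\theta_2m}.\qedhere
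\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $\nu=n-s=\sigma d$ and
\[
K=\Bigl\lfloor\frac{\log d}{2\log(6\sigma+6)}\Bigr\rfloor.
\]
If $K<3$, the asserted exponent is negative once $C_0$ is large enough, and there is nothing to prove. So let $K\geq3$. Then $d\geq12^6$ and $d\leq\nu\leq d^2$.

Apply Proposition~\ref{prop:general} in $\nu$ variables with $\eta=1/K$. We have $k\leq2\sigma K+1$, so
\[
b\leq\binom{k+K}K\leq\Bigl(\frac{3(k+K)}K\Bigr)^K\leq(6\sigma+6)^K\leq\sqrt d.
\]
It follows that
\[
\theta_1=1-\frac2K-\frac4d>0,\qquad
\theta_2\geq\sigma\Bigl(1-\frac1e-\frac{\log(4d^4)}{\sqrt d}\Bigr)>0.
\]
Since $1/K=O(\log2\sigma/\log d)$ with an absolute constant, the theorem follows from Lemma~\ref{lem:slice}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The $N$-th term of the singular series is a sum of at most $N$ normalized exponential sums modulo $N$. So it suffices to find an admissible $\theta>2$. If $n-s\geq3d$, Theorem~\ref{thm:A} provides one. If $2d+C_1d/\log d\leq n-s<3d$, Theorem~\ref{thm:B} provides one as soon as $C_1>3C_0\log6$.
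\end{proof}

\section*{Some remarks}

\emph{Intermediate ranges.} Fix $K\geq4$ and $\varepsilon>0$, and suppose that $d\leq n-s\leq d^{1+1/(K-3)-\varepsilon}$. For fixed $\eta$, the number $b$ in Proposition~\ref{prop:general} is $O(\sigma^{K-2})$, so $b\log d=o(n-s)$ as $d\to\infty$. Letting $\eta$ tend to zero slowly, we find that $(1-1/K-o(1))(n-s)/d$ is admissible. For example, three quarters of the conjectured exponent is reached asymptotically for $d\leq n-s\leq d^{2-\varepsilon}$.

\emph{Cubics, uniformly in $p$.} For $r=1$, Cluckers and Nguyen \cite{CN} prove their conjecture for moduli that are $(d+2)$-th power free. For $d=3$ this covers $m\leq4$. For $m\geq5$ we have $\lfloor2m/3\rfloor\geq4m/7$. By Theorem~\ref{thm:A}, the exponent $2\gamma(n-s)/7>0.27(n-s)$ is therefore admissible for a cubic polynomial, in place of $(n-s)/4$.

\emph{Poles of local zeta functions.} Let $r=1$, and suppose that \eqref{eq:adm} holds for one prime $p$ and all $\varepsilon>0$. The identity
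\[
p^m\vol\{x\in\Z_p^n\mid f(x)\equiv0\bmod p^m\}=\sum_{y\in p^{-m}\Z_p/\Z_p}E_p(y)
\]
shows that $(1-p^{-1-t})\int_{\Z_p^n}|f|^t\,|dx|$ is holomorphic for $\operatorname{Re}t>-\theta$. So, for every $p$, the poles of Igusa's zeta function in that half plane have real part $-1$. Here $\theta$ may be $2\gamma(n-s)/(3d-3)$ or the exponent of Theorem~\ref{thm:B}. This proves the strong monodromy conjecture for these zeta functions in that range; compare \cite[\S2]{CN} and \cite{N1}.

\emph{What remains open.} We have not shown that $(n-s)/d$ is admissible. The proof of Theorem~\ref{thm:A} uses no cancellation between different balls of radius $p^{-\lceil m/3\rceil}$. The proof of Theorem~\ref{thm:B} works with larger balls, but it needs the number $b$ of multipliers to be small compared with $n-s$. Since $b$ grows like a power of $\sigma$, that proof adds nothing to Theorem~\ref{thm:A} when $n-s$ is much larger than $d^2$.

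\end{document}
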